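\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\vp}{\varphi}
\newcommand{\md}{\mathrm{mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}

\begin{document}
\title[Modular tensor categories up to rank ten]{On classification of modular tensor categories up to rank ten}
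\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the unitary modular tensor categories of rank $\leq 10$ up to ribbon equivalence. There are exactly $343$ of them, and each is determined by its modular data. Modular data also determine every modular tensor category of rank $\leq 6$, unitary or not, and every pseudo-unitary one of rank $\leq 11$ outside two Galois orbits of rank $11$. The proof starts from the list of modular data of Ng, Rowell and Wen. For the exotic entries of that list, we show that the eigenvalues of rotations force an algebra structure on an object $\one\oplus X$.
\end{abstract}
\maketitle

\section{Introduction}

A modular tensor category (MTC) is the algebraic input for a $(2+1)$-dimensional topological quantum field theory, and a unitary MTC (UMTC) is the standard model for the anyons of a topological phase of matter. Only finitely many MTCs have a given rank, that is, a given number of simple objects \cite{BNRW1}, so one can try to list them rank by rank. Rowell, Stong and Wang began this program in \cite{RSW}, where they showed that there are $35$ UMTCs of rank $\leq 4$ up to ribbon equivalence.

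The classification has two steps. The first is to list the possible modular data $(S,T)$. This was done for rank $5$ in \cite{BNRW2}, for rank $6$ in \cite{NRWW}, and by computer up to rank $11$, with most of rank $12$, in \cite{NRW}. A numerical search now reaches rank $22$ \cite{Atlas}. The second step is to find all categories with given data. There can be more than one, as Mignard and Schauenburg showed in rank $49$ \cite{MS}. Uniqueness in low rank is expected in \cite{NRW}, and it is assumed in work on conformal field theories such as \cite{WHL}. Results on the second step include a classification in rank $5$ up to monoidal equivalence \cite{BNRW2}, the metaplectic categories \cite{ACRW}, categories with the fusion rules of classical quantum groups \cite{KW,TbW,CGY}, and a computer enumeration of multiplicity-free categories of rank $\leq 7$ \cite{Ve}. They leave out, among others, the exotic data that begin to appear in rank $8$.

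Our main result, Theorem \ref{main}, says that an MTC is determined up to ribbon equivalence by its modular data in each of the following cases:
\begin{itemize}
\item its rank is $\leq 6$;
\item its rank is $\leq 10$, and it has a pseudo-unitary Galois conjugate;
\item its rank is $11$, it has a pseudo-unitary Galois conjugate, and its data lie outside two specific Galois orbits.
\end{itemize}
It follows that there are exactly $343$ UMTCs of rank $\leq 10$. We do not settle the two remaining orbits of rank $11$, nor do we classify the MTCs of rank $\geq 7$ without a pseudo-unitary Galois conjugate. The cited lists of modular data are the only computer calculations on which the uniqueness proofs depend.

In \cite{RSW} the second step was carried out by solving the pentagon and hexagon equations. Our technique is to study instead the rotation of diagrams with four ends, whose eigenvalues can be read from the modular data. When $X\ot X$ is small, this gives skein relations, in the manner of \cite{TbW,MPS}. In the harder cases, a dimension count shows that $\one\oplus X$ is an algebra. One form of the count is an inequality of Scott \cite{Sc}. We then identify the category from the modules over this algebra. For the data of near-group type, Yu \cite{Yu} showed, when $n$ and $n+4$ are prime, that a non-trivial \'etale algebra leads to a near-group category of type $\Z_n+n$; here we prove that the algebra exists for $n=5,7$. Unitary near-group categories of these orders were classified by Izumi \cite{Iz} and by Evans and Gannon \cite{EG}, and equations for the non-unitary case are given in \cite{HLLPR}. Unitary categories generated by two Fibonacci objects were classified by Liu \cite{Liu}. We prove directly the two uniqueness statements that we need, because a category with given data is not known in advance to be unitary.

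Section \ref{rot} contains the general tools. Section \ref{qg} treats the data that come from quantum groups and gauging, and Section \ref{exotic} the exotic data. The classification is assembled in Section \ref{class}, and Section \ref{conjs} records what remains open.

Table \ref{tab} summarizes the result. Every UMTC of rank $\leq 10$ is a Deligne product of the prime ones counted there. We write $(X_r,k)$ for the quantum group category of type $X_r$ at level $k$. The subscript $0$ denotes the subcategory of weights in the root lattice, and the superscript $\md$ denotes its modularization. Each row includes all Galois conjugates with positive dimensions. The gaugings in rows 7 and 8 are listed in the proof of Theorem \ref{gauge}, and rows 10 and 11 are described in Section \ref{exotic}.

\begin{table}[ht]
\caption{Prime UMTCs. The column for rank $11$ omits six data.}\label{tab}
\footnotesize
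\begin{tabular}{|r|p{5.6cm}|*{10}{c}|}
\hline
 & Rank &2&3&4&5&6&7&8&9&10&11\\
\hline\hline
1& Pointed &2&2&6&2&&2&4&2&&2\\
2& Non-pointed minimal modular extensions of $(A_1,k)_0$, $k=2,6,10$ &&8&&&&16&&&16&16\\
3& $(A_1,k)_0$, $k$ odd &2&2&2&2&2&2&2&2&2&2\\
4& $(A_1,4m)_0^{\md}$, $3\leq m\leq 9$ &&&&2&2&2&2&2&2&2\\
5& $(G_2,3)$, $(G_2,4)$ &&&&&2&&&4&&\\
6& $(C_3,3)_0$ &&&&&&&&&1&\\
7& $\Z_2$-gaugings of odd pointed MTCs &&&&4&4&4&8&4&4&8\\
8& Other gaugings &&&&&&&&4&11&8\\
9& $(A_2,5)_0$, $(A_2,9)_0^{\md}$, $(A_4,5)_0^{\md}$ &&&&&&2&&2&1&\\
10& Factors of near-group centers &&&&&&&3&&2&\\
11& The center of $2D2$ &&&&&&&&&1&\\
\hline
 & Prime &4&12&8&10&10&28&19&20&40&38\\
 & All, including products &4&12&18&10&50&28&63&81&76&38\\
\hline
\end{tabular}
\end{table}

\section{Rotations and modular data}\label{rot}

All categories are over $\C$. The modular data of an MTC are the unnormalized matrix $\tilde S$ and the twists $\theta_U$, up to relabelling. We put $S=\tilde S/D$, where $D^2$ is the global dimension, and we write $d_U$ for quantum dimensions and $N_X$ for fusion matrices. An MTC is \emph{determined by its data} if every MTC with the same data is ribbon equivalent to it. Throughout, $\vp=(1+\sqrt5)/2$.

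\subsection{Indicators}
We use the following facts about a simple object $X$ with self-braiding $\sigma\in\End(X\ot X)$.

\begin{enumerate}
\item[(I1)] The rotation of $\Hom(\one,X^{\ot k})$ has trace $\nu_k(X)=(ST^kN_XT^{-k}S^{-1})_{\one,\one}$ \cite{NS1}.
\item[(I2)] The eigenvalues of $\sigma$ on each $\Hom(U,X\ot X)$ are determined by the data \cite{BJT}. Their squares equal $\theta_U/\theta_X^2$.
\item[(I3)] If $\theta_X=1$, then $\sigma_1\cdots\sigma_{k-1}$ has trace $\tau_k(U)=(ST^kN_XT^{-k}S^{-1})_{U,\one}$ on $\Hom(U,X^{\ot k})$ \cite{NS2,BJT}. This is the coefficient of $U$ in the $(k,1)$-curve on a solid torus. We use it only when $S$ is real, and then a change of conventions only conjugates it.
\item[(I4)] For a simple object $x$ of a spherical fusion category $\mF$, the trace of $\theta^k$ on the induced object $\Ind(x)\in\mZ(\mF)$ is $\nu_k(x)\dim\mF$ \cite{NS1}. It vanishes for $k=1$ and $x\neq\one$.
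\end{enumerate}

Suppose that $X\neq\one$ and $\nu_2(X)=1$, so that strands labelled $X$ are unoriented. Let $V=\End(X\ot X)\cong\Hom(\one,X^{\ot4})$, with the non-degenerate form $\langle x,y\rangle=\tr(xy)$. Let $E\in V$ be the cup-cap, and let $R$ be the rotation of $V$ by one strand. Then $R$ is self-adjoint, and
\begin{equation}\label{R}
R(1)=E,\qquad R(E)=1,\qquad R(\sigma^{\pm1})=\sigma^{\mp1}.
\end{equation}
The operator $R^2$ is an anti-automorphism of $V$, with trace $\sum_U N_{XX}^U\nu_2(U)$. Since $R^4=1$, the $(-1)$-eigenspace $V^-$ of $R$ satisfies
\begin{equation}\label{minus}
\dim V^-=\tfrac14\bigl(\dim V+\tr R^2-2\operatorname{Re}\nu_4(X)\bigr).
\end{equation}
If $\theta_X=1$, then $R=\sigma_1\sigma_2\sigma_3$, where $\sigma_1$ and $\sigma_3$ are left and right multiplication by $\sigma$.

\subsection{Algebras}
For a trivalent vertex $m\in\Hom(\one,X^{\ot3})$, let $I(m)\in V$ be the diagram with two vertices $m$ joined by one edge. It is fixed by $R^2$.

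\begin{prop}\label{alg}
Let $M\neq0$ be a space of rotation-invariant vectors in $\Hom(\one,X^{\ot3})$.
\begin{enumerate}
\item If $0\neq m\in M$ and $I(m)+\alpha E$ is fixed by $R$ for some $\alpha\in\C$, then $\one\oplus X$ is a separable algebra. It is commutative if $\theta_X=1$ and $\sigma m=m$.
\item Such an $m$ exists if $1-E$ and all the vectors $I(m)-RI(m)$, $m\in M$, lie in a subspace $N\subset V$ with $\dim N\leq\dim M$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Define the product $X\ot X\to X\oplus\one$ by $m$ and $\alpha$ times the cap. Associativity of $X^{\ot3}\to\one$ is the invariance of $m$, and associativity of $X^{\ot3}\to X$ is the invariance of $I(m)+\alpha E$. The only possible proper non-zero ideal is $X$, which is not nilpotent because $m\neq0$. An algebra without non-zero nilpotent ideals in a finite tensor category is exact \cite{CST}. In a fusion category over $\C$ this means separable. The last assertion is clear.

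(2) We need $I(m)-RI(m)\in\C(1-E)$. This is a system of $\dim N-1$ quadratic equations on the projective space of $M$, which has dimension at least $\dim N-1$. Hence it has a solution.
\end{proof}

A connected commutative separable algebra $A$ is called \'etale. For an \'etale algebra in an MTC $\mC$ with positive dimensions, we use the following results of \cite{KO,DMNO}. The modules form a spherical fusion category $\mC_A$. A simple module is local if and only if its twist is a scalar. The local modules form an MTC $\mC_A^0$ of dimension $\dim\mC/(\dim A)^2$, and the forgetful map from $\mC_A^0$ to $\mC$ intertwines the normalized $S$-matrices. Finally,
\begin{equation}\label{center}
\mZ(\mC_A)\cong\mC\boxtimes(\mC_A^0)^{\mathrm{rev}}.
\end{equation}

The next lemma is a form of Scott's inequality \cite{Sc}.

\begin{lemma}\label{scott}
Let $\sigma$ and $R$ be invertible self-adjoint operators on a space $V$ with a non-degenerate symmetric form, with $R^2=1$. Let $\epsilon=\pm1$ and $\lambda\neq0$. If
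\[\dim\ker(\sigma-\lambda)+\dim\ker(R-\epsilon)+\dim\ker(\sigma R-\epsilon\lambda)>\dim V,\]
then there is a vector $z\neq0$ with $\sigma z=\lambda z$ and $Rz=\epsilon z$.
\end{lemma}

\begin{proof}
Call the three kernels $V_1,V_2,V_3$. For $z\in V_1$ and $y\in V_3$ we have $\langle Rz,y\rangle=\epsilon\lambda\langle z,\sigma^{-1}y\rangle=\epsilon\langle z,y\rangle$. So $R-\epsilon$ maps $V_1$ into $(V_2+V_3)^\perp$. If no $z$ as in the statement exists, then this map is injective and $V_2\cap V_3=0$, contrary to the inequality.
\end{proof}

\subsection{Comparing two categories}
Let $\mP$ be a linear ribbon category with $\End(\one)=\C$. A morphism $f$ is negligible if $\tr(fg)=0$ for all $g$. Let $\mB$ be the additive idempotent completion of the quotient of $\mP$ by the negligible morphisms. In our applications $\mP$ is a category of diagrams in which each closed diagram is identified with its value.

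\begin{lemma}\label{compare}
Suppose that $\mB$ is a fusion category, and let $\Phi$ be a ribbon functor from $\mP$ to an MTC $\mC$. Assume that either
\begin{enumerate}
\item[(a)] $\mC$ has positive dimensions, or
\item[(b)] $\dim\Hom_\mC(\one,\Phi U)\leq\dim\Hom_\mB(\one,U)$ whenever $\Hom_\mP(\one,U)\neq0$.
\end{enumerate}
Then $\Phi$ factors through $\mB$. If the objects $\Phi U$ generate $\mC$, then $\mC$ is the modularization of $\mB$, and so depends only on $\mP$.
\end{lemma}

\begin{proof}
The kernel of $\Phi$ consists of negligible morphisms. In case (b), equality follows by counting dimensions. In case (a), let $\mathcal Q$ be the additive idempotent completion of $\mP/\ker\Phi$. It has finite-dimensional Hom spaces, its indecomposable objects have positive dimension, and its nilpotent endomorphisms have trace zero. Hence the negligible morphisms form the radical of $\mathcal Q$, and the indecomposable objects correspond to the simple objects of $\mB$. These are finite in number, so the radical is nilpotent. If $f\colon\one\to U$ is negligible, then $f^{\ot k}$ is a composite of $k$ negligible morphisms. So $\Phi(f)^{\ot k}=0$ for large $k$, and $\Phi(f)=0$.

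The last assertion is the theorem of Brugui\`eres \cite{Br} that the MTC receiving a dominant ribbon functor from a given premodular category is unique.
\end{proof}

\begin{lemma}\label{finite}
Let $\mC'$ be a UMTC generated by a self-dual simple object $X$. Suppose that the objects of $\mP$ are the powers of one self-dual object, and that a ribbon functor $\mP\to\mC'$ sends this object to $X$ and has image closed under adjoints. Then $\mB$ is a fusion category.
\end{lemma}

\begin{proof}
The trace form is positive definite on the image. So $\mB$ is semisimple and maps faithfully to $\mC'$. Its transparent objects go to multiples of $\one$, and therefore form $\Rep(\Gamma)$, where $\Gamma$ is the automorphism group of this fiber functor. Conversely, let $U\in\mB$ be simple, with image containing $\one$. An $X$-loop around $U$ acts by a scalar, which must be $d_X$. The double braiding of $X$ and $U$ is then a unitary of trace $d_Xd_U$, so $U$ is transparent. Hence
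\[\Hom_{\mC'}(\one,X^{\ot k})=\bigoplus_{U\text{ transparent}}\Hom_\mB(U,X^{\ot k})\ot\Hom_{\mC'}(\one,U).\]
Thus $\Gamma$ acts faithfully on the collection of these spaces, compatibly with tensor products and contractions. Each element of $\Gamma$ gives a tensor autoequivalence of $\mC'$ fixing $X$, and these fall into finitely many isomorphism classes by Ocneanu rigidity \cite{ENO1}. An element that gives the trivial class acts by $\lambda^k$ on the $k$th space, and $\lambda^2=1$ because the cup is fixed. So $\Gamma$ is finite. Finally, if simple objects $U,U'$ of $\mB$ share a summand in $\mC'$, then $U'$ is a summand of $U\ot U''$ for a simple transparent $U''$. Hence $\mB$ has finitely many simple objects.
\end{proof}

\section{Data from quantum groups and gauging}\label{qg}

In the proofs of this section, $\mC'$ is the named category and $\mC$ is any MTC with the same data. Since Galois conjugation preserves equivalence, one member of each Galois orbit suffices. Besides the entries of Table \ref{tab}, we need the MTC $\mathcal N_6$ of rank $6$, which is the root lattice part of the quantum group category of $\mathfrak{sp}_4$ at $q=e^{\pi i/9}$. It is called $PSO(5)_{3/2}$ in \cite{NRWW}.

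\begin{theorem}\label{skein}
The MTCs in rows 3--6 of Table \ref{tab}, and $\mathcal N_6$, are determined by their data.
\end{theorem}

\begin{proof}
In each case we name a simple generator $X$ with $\nu_2(X)=1$, such that $X\ot X$ is multiplicity-free with at most three summands other than $\one$, and $\sigma$ has distinct eigenvalues on those summands. Then $E,1,\sigma,\sigma^{-1}$ span $V$. By (I2) and \eqref{R}, the algebra $V$, together with $\sigma$, $R$, the trace and the minimal idempotents, is the same for $\mC$ and $\mC'$. Where $X$ is a summand of $X\ot X$, we have $\nu_3(X)=1$, and we normalize the vertex so that $I=I(m)$ is idempotent. Put $H=R(I)$. We show that closed ribbon diagrams have the same values in $\mC$ and $\mC'$, and then apply Lemma \ref{compare} to both.

\medskip\noindent{\bf Case 1.} Type $A_1$.

Let $X$ have spin $1$, and put $\ell=k+2$. On spins $1$ and $2$, where present, $\theta_X\sigma$ has the eigenvalues $-e^{2\pi i/\ell}$ and $e^{6\pi i/\ell}$. The elements $1,E,I$ span $V$. So crossings can be removed, and $H$ can be rewritten in terms of $1,E,I$. Rotating this relation, we can shrink any face of a planar graph, modulo graphs with fewer vertices. This evaluates all closed diagrams. The category $\mB$ is $(A_1,k)_0$, the even part of the Temperley--Lieb quotient, and Lemma \ref{compare}(a) applies.

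\medskip\noindent{\bf Case 2.} Type $G_2$.

Let $X$ be the $7$-dimensional representation, and $\ell=7$ or $8$. The three eigenvalues of $\theta_X\sigma$ are $-e^{2\pi i/\ell}$, $-e^{4\pi i/\ell}$ and $e^{14\pi i/3\ell}$. Kuperberg's formula \cite{Ku} expresses $\sigma$ in terms of $1,E,I,H$, so these form a basis of $V$. The coefficient of $H$ in $\sigma$ is non-zero, since otherwise $\sigma$ would have equal eigenvalues on the last two summands. The same argument for $\sigma^{-1}=R\sigma$ shows that the coefficient of $I$ is non-zero. Relations in $V$ remove crossings, and faces with at most four sides.

For pentagons we follow \cite{MPS}. A strand passing over two legs of a vertex equals a strand passing over the third leg. Expand all three crossings in this identity. Exactly one term is the pentagon, and its coefficient is non-zero. Every other term has fewer vertices or a face with at most four sides. So the pentagon also reduces to graphs with fewer vertices. By Euler's formula this evaluates all closed diagrams. Lemmas \ref{finite} and \ref{compare}(a) finish the case.

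\medskip\noindent{\bf Case 3.} Type $C$.

Let $W$ be the natural representation, and let $J$ be the non-trivial invertible object of the full quantum group category. In both cases $J$ lies outside the root lattice, so $X=W\ot J$ lies in $\mC'$. There are two non-trivial summands of $X\ot X$, and the ratio of the eigenvalues of $\sigma$ on them is $-q^2\neq1$. Thus $\sigma^{-1}$ is a combination of $1,E,\sigma$ in which $\sigma$ has non-zero coefficient. This is a Kauffman skein relation, and it evaluates all links.

By Schur--Weyl duality in type $C$, which holds for every $q$ \cite{Hu}, tangles span $\End(W^{\ot k})$. Tangles labelled by $J$ act by scalars, so tangles also span $\End_{\mC'}(X^{\ot k})$. Therefore $\mB$ is the fusion subcategory of $\mC'\boxtimes\Rep(\Z_2)$ generated by $X\boxtimes\mathrm{sgn}$. Since $\mC$ has the fusion rules of $\mC'$, Lemma \ref{compare}(b) applies.
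\end{proof}

\begin{theorem}\label{gauge}
The MTCs in rows 1, 2, 7 and 8 of Table \ref{tab} are determined by their data.
\end{theorem}

\begin{proof}
\noindent{\bf Case 1.} Row 1.

A pointed MTC with positive dimensions is determined by its group of simple objects and the quadratic form given by the twists.

\medskip\noindent{\bf Case 2.} Row 2.

Let $\mB$ be $(A_1,k)_0$ or its complex conjugate, as appropriate. For $k=2$ it is the category $\mathrm{sVec}$ generated by the fermion. For $k=6,10$, Case 1 of the previous proof gives a ribbon functor $\mB\to\mC$, which is fully faithful because the fusion rules agree. Thus $\mC$ and $\mC'$ are minimal modular extensions of the same $\mB$. These extensions form a torsor over the group of minimal modular extensions of $\mathrm{sVec}$. That group is cyclic of order $16$, and its generator shifts the central charge by $1/2$. (See \cite{LKW}, and \cite{JFR} for the statement without unitarity.) The central charges agree, so $\mC\cong\mC'$.

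\medskip\noindent{\bf Case 3.} Rows 7 and 8.

Here the invertible objects of twist $1$ form $\Rep(G)$ for an abelian group $G$. So $\mC$ is the equivariantization of a $G$-crossed braided extension of an MTC $\mC_0$. By \cite{ENO2}, such an extension is determined by a homomorphism from $G$ to the braided autoequivalences of $\mC_0$, an element of a torsor over $H^2(G,\mathrm{Inv}\,\mC_0)$, and an element of a torsor over $H^3(G,\C^\times)$. The dimensions and twists of $\mC_0$, and the number of objects fixed by $G$, can be read from the centralizer of $\Rep(G)$. They identify $\mC_0$ and the action as follows. Row 7 is (i), and row 8 consists of (ii)--(v).

\begin{enumerate}
\item[(i)] $G=\Z_2$, and $\mC_0$ is pointed of odd order $\leq15$. Only the unit is fixed, so the action is inversion. Here $H^2=0$.
\item[(ii)] $G=\Z_2$, and $\mC_0$ is the square of a Fibonacci category. The only non-trivial braided autoequivalence is the swap, and $H^2=0$.
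\item[(iii)] $G=\Z_3$, and $\mC_0=(D_4,1)$. The two non-trivial actions are conjugate, and $H^2=0$.
\item[(iv)] $G=\Z_2$, acting by inversion on a pointed $\mC_0$ of order $6$. Here $H^2=\Z_2$. One class gives the products of a semion category with categories of type (i). Since $\mC$ is prime, it has the other class.
\item[(v)] $G=\Z_2^2$, and $\mC_0$ is a semion category, on which the action is trivial. A class in $H^2(G,\Z_2)$ is determined by its restrictions to the three subgroups of order $2$. A trivial restriction would make the twists in the corresponding graded component fourth roots of unity. In our data they are primitive $16$th roots, so all three restrictions are non-trivial.
\end{enumerate}

It remains to determine the class in $H^3$. For $G=\Z_p$, changing it by a non-zero element multiplies $\theta^p$ on each non-trivial graded component by a primitive $p$th root of unity, as for the twisted doubles of $\Z_p$ \cite{BBCW}. In each of our data, $\theta^p$ takes a single value on the simple objects of least dimension in such a component. So the data determine the class. For $G=\Z_2^2$, this argument determines the three restrictions of the class, and they determine it, since $H^3(\Z_2^2,\C^\times)\cong H^3(\Z_2,\C^\times)^3$ under restriction. Hence $\mC$ and $\mC'$ are braided equivalent. Both have positive dimensions, so the equivalence is ribbon.
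\end{proof}

The category $(A_4,5)_0^{\md}$ and the center in row 11 have similar data \cite{NRW,GI1}, which we record together. The labels are $\one,X,Y_1,\dots,Y_6,W_1,W_2$, and we put $Y=Y_1$. The first three rows of $20S$ are
\begin{equation}\label{S10}
\begin{pmatrix}
5-2\sqrt5&5+2\sqrt5&5&5&\cdots&5&4\sqrt5&4\sqrt5\\
5+2\sqrt5&5-2\sqrt5&5&5&\cdots&5&-4\sqrt5&-4\sqrt5\\
5&5&15&-5&\cdots&-5&0&0
\end{pmatrix},
\end{equation}
and $S_{W_i,Y_j}=0$. Thus $d_X=\vp^6$, $d_Y=\sqrt5\vp^3$, $d_W=4\vp^3$ and $D=4d_Y$. The objects $X,Y,W_i$ have $\nu_2=1$, and $\theta_X=1$. With $\zeta_5=e^{2\pi i/5}$, the other twists are
\begin{align*}
&\theta_{Y_j}=-1, &&\theta_{W_i}=\zeta_5^{\pm1} &&\text{for }(A_4,5)_0^{\md},\\
&(\theta_{Y_j})=(1,1,i,i,-i,-i), &&\theta_{W_i}=\zeta_5^{\pm2} &&\text{for row 11}.
\end{align*}
The Verlinde formula gives
\begin{equation}\label{YY}
Y\ot Y=\one+2Y+2X+W_1+W_2,\qquad N_{XX}^X=4,\qquad N_{XY}^X=2.
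\end{equation}
So $V=\End(Y\ot Y)$ has dimension $11$, and $\tr R^2=7$. Put $x=\theta_{W_1}^4+\theta_{W_2}^4$. Diagonalizing $N_Y$ in (I1) gives
\[\nu_4(Y)=(5+2\sqrt5)\Bigl(\frac{3+x}{5}\Bigr)^2+(5-2\sqrt5)\Bigl(\frac{2-x}{5}\Bigr)^2,\]
which is $5$ for the first datum and $1$ for the second. By \eqref{minus},
\begin{equation}\label{Vm}
\dim V^-=2\text{ for }(A_4,5)_0^{\md},\qquad \dim V^-=4\text{ for row 11}.
\end{equation}

\begin{theorem}\label{typeA}
The MTCs in row 9 of Table \ref{tab} are determined by their data.
\end{theorem}

\begin{proof}
Let $Y$ be the adjoint representation. It generates $\mC'$, its twist is not $1$, and $\mC'$ has no non-trivial invertible objects.

\medskip\noindent{\bf Step 1.} $A=\one\oplus Y$ is a separable algebra in $\mC$.

The eigenvalues of the rotations of $\Hom(\one,Y^{\ot k})$ for $k=3,4$ are determined by the data, so we may compute them in $\mC'$. If this space has its classical dimension, they are the classical eigenvalues, because a rotation has finite order and varies continuously with $q$. This applies for $k=3$ in all three cases. The classical invariants $\tr(xyz)$ and $\tr(xzy)$ show that the rotation is trivial on a space of dimension $2$.

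For $A_2$ it also applies for $k=4$. The invariants are spanned by six single traces and three double traces, with one totally symmetric relation. The rotation permutes the former in cycles of lengths $1,1,4$, and the latter in cycles of lengths $1,2$. So $\dim V^-=2$. For $A_4$ the same holds by \eqref{Vm}. Now apply Proposition \ref{alg} with $N=V^-$.

\medskip\noindent{\bf Step 2.} $A$ has the form $U\ot U^*$ in a larger category.

The left and right centers of $A$ are subobjects of $A$ with trivial twist \cite{FFRS}, so both equal $\one$. Hence both $\alpha$-induction functors from $\mC$ to the $A$-bimodules are fully faithful \cite{FFRS}, and they are equivalences by dimension. This means that $\mC_A$ is an invertible $\mC$-module category \cite{ENO2}. Let $r$ be its order. The obstruction groups $H^3(\Z_r,\mathrm{Inv}\,\mC)$ and $H^4(\Z_r,\C^\times)$ vanish. By \cite{ENO2}, there is a $\Z_r$-crossed braided extension of $\mC$ whose component of degree $1$ is $\mC_A$.

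The module $A$ is a simple object $U$ of this component, with $U\ot U^*\cong\one\oplus Y$. The crossed braiding of $U$ with $U^*$ shows that $U$ is fixed by $\Z_r$. So $U$ lifts to the equivariantization. The latter is braided and pseudo-unitary, and we give it the ribbon structure with positive dimensions.

\medskip\noindent{\bf Step 3.} The skein relation.

We have $\dim\End(U\ot U)=\dim\End(U\ot U^*)=2$. The braiding $c$ of $U$ is not a scalar, since $\theta_Y\neq1$. After rescaling the crossings, it therefore satisfies the HOMFLY relation $c-c^{-1}=z$. Let $a$ be the value of a curl. The relation shows that $a-a^{-1}=z\,d_U$, and that the rescaled double braiding of $U$ and $U^*$ is $1$ on $Y$. The latter means $a^2=\theta_Y$. Since $d_U=\sqrt{1+d_Y}$, the data determine $(a,z)$ up to a common sign, which can be absorbed in $c$.

Let $\mP$ be the category of framed oriented tangles whose boundary words are powers of $\uparrow\downarrow$. The rescaling does not affect the braiding or the twist of such words, and they have degree zero. Forgetting the equivariant structure thus gives a ribbon functor $\mP\to\mC$ with $\uparrow\downarrow\;\mapsto\one\oplus Y$. The values of closed diagrams are the same for $\mC$ and $\mC'$. The category $\mB$ is the root lattice part of the corresponding quantum group category \cite{TW}, and Lemma \ref{compare}(a) applies.
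\end{proof}

\section{Exotic data of rank $8$ and $10$}\label{exotic}

\subsection{Near-group data}
Let $n=5$ or $7$. Let $(G,q_1)$ and $(H,q_2)$ be abelian groups of orders $n$ and $n+4$ with non-degenerate quadratic forms, and write $\langle\,,\rangle$ for the associated bicharacters. Put $a=n^{-1/2}$, $b=(n+4)^{-1/2}$, and
\[\alpha_k=a\sum_{g\in G}q_1(g)^k,\qquad\beta_k=b\sum_{h\in H}q_2(h)^k.\]
Assume $\alpha_1=-\beta_1$. The following data of rank $n+3$ come from \cite{EG,GI2}. The labels are $\one,X,Z_g,Y_h$, where $g$ and $h$ are non-zero and taken up to sign. The twists are $1,1,q_1(g),q_2(h)$, and
\begin{equation}\label{NG}
S=\begin{pmatrix}
\frac{a-b}2&\frac{a+b}2&a&b\\[2pt]
\frac{a+b}2&\frac{a-b}2&a&-b\\[2pt]
a&a&2a\operatorname{Re}\langle g,g'\rangle&0\\
b&-b&0&-2b\operatorname{Re}\langle h,h'\rangle
\end{pmatrix}.
\end{equation}
The dimensions are $1,t,t+1,t-1$, where $t+t^{-1}=n+2$. For $n=7$ there are two such data. For $n=5$ there are two with $H=\Z_9$, one with $H=\Z_3^2$ anisotropic, and one with $H=\Z_3^2$ hyperbolic. The last is known not to be realizable \cite{Atlas}, and this also falls out of the proof below.

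\begin{theorem}\label{ngthm}
No MTC has the hyperbolic datum. Each of the other five data \eqref{NG} belongs to at most one MTC.
\end{theorem}

\begin{proof}
Let $\mC$ have one of these data.

\medskip\noindent{\bf Step 1.} $A=\one\oplus X$ is an \'etale algebra.

Let $P$ be the matrix that exchanges $\one$ and $X$, fixes each $Z_g$, and negates each $Y_h$. It commutes with $S$ and $T$. Let $w$ be the sum of all labels other than $\one$. The Verlinde formula gives $N_X=P+ww^{\mathrm t}$. In particular $X\ot X$ contains every simple object once, so $V$ is commutative of dimension $n+3$, and $R^2=1$.

By (I3), $\tau_k(U)=\delta_{U,X}+y_U\overline{y_\one}$, where $y=ST^kw$. We compute
\[y_\one=\frac{\alpha_k+\beta_k}2,\qquad y_X=\frac{\alpha_k-\beta_k}2,\qquad y_{Y_h}=-b\sum_{h'\in H}\langle h,h'\rangle q_2(h')^k.\]
The standard evaluation of Gauss sums gives $\alpha_2=\beta_2$ and $\alpha_4=-\beta_4$. So $\sigma=1$ on $\one$ and on $X$. Completing the square, we find that $\sigma$ acts on $Y_h$ as minus the square root of odd order of $q_2(h)^{\pm1}$. On $Z_g$ we have $\sigma^2\neq1$. Hence $\ker(\sigma-1)$ is spanned by $E$ and $I(m)$, where $m$ spans $\Hom(\one,X^{\ot3})$. Since $\sigma m=m$ and $\theta_X=1$, the vertex $m$ is rotation-invariant. Also $\tr R=\nu_4(X)=0$, so both eigenspaces of $R$ have dimension $(n+3)/2$.

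As $V$ is commutative, $R=\sigma_1\sigma_2\sigma_1$. So $\sigma R=(\sigma_1\sigma_2)^{-1}$ has order $3$, and its trace is $\tau_3(X)$ up to conjugation. We obtain the following values.
\[\begin{array}{c|c|c|c}
H&\text{Gauss sums}&\tau_3(X)&\dim\ker(\sigma R-1)\\ \hline
\Z_{11}&\alpha_3=\beta_3&1&4\\
\Z_9&\alpha_3=1,\ \beta_3=\pm i\sqrt3&(1\mp i\sqrt3)/2&3\\
\Z_3^2\text{ anisotropic}&\alpha_3=-1,\ \beta_3=3&-1&2
\end{array}\]
In the hyperbolic case $\alpha_3=1$ and $\beta_3=3$. Then $\nu_3(X)=4$, which is impossible on a space of dimension $1$.

For $H=\Z_{11}$ and $H=\Z_9$, apply Lemma \ref{scott} with $\epsilon=\lambda=1$. The required inequalities are $2+5+4>10$ and $2+4+3>8$.

In the anisotropic case, let $\omega=e^{2\pi i/3}$. The eigenvalue $-\omega$ of $\sigma$ has multiplicity $2$, and the eigenvalue $\omega$ of $\sigma R$ has multiplicity $3$. As $2+4+3>8$, the lemma gives $u\neq0$ with $\sigma u=-\omega u$ and $Ru=-u$. Then $\tr u=\langle u,RE\rangle=-\langle u,E\rangle=0$. So $u$ is a multiple of the difference of the idempotents of two objects $Y_h$, and $\langle u,u\rangle\neq0$. Now apply the lemma to $u^\perp$ with $\epsilon=\lambda=1$; the inequality is $2+4+2>7$.

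In every case some non-zero combination of $E$ and $I(m)$ is fixed by $R$. Since $E$ is not fixed, Proposition \ref{alg}(1) applies.

\medskip\noindent{\bf Step 2.} $\mC_A$ is a near-group category.

The dimensions of the Hom spaces between the free modules $U\ot A$ are the entries of $1+P+ww^{\mathrm t}$. Hence all $Y_h\ot A$ are isomorphic to one simple module $\rho$, of dimension $t-1$, and $X\ot A=A\oplus\rho$. Each $Z_g\ot A$ is the sum of $\rho$ and two further simple modules, which occur in no other free module on a simple object. Their dimensions add up to $2$, so they are invertible. Their underlying object is $Z_g$, so they are local, with twist $q_1(g)$.

Since $\dim\mC_A^0=n$, it follows that $\mC_A^0$ is the pointed category of $(G,q_1)$. By dimensions,
\begin{equation}\label{ngrule}
\rho\ot\rho=\bigoplus_{g\in G}g\oplus n\rho.
\end{equation}
Also $\nu_2(\rho)=1$, since $\rho$ occurs once in $X\ot A$. By \eqref{center}, $\Ind(\rho)=w\boxtimes\bigoplus_g g$, so the data determine $\nu_3(\rho)$ by (I4). By Proposition \ref{ngprop} below, they determine $\mC_A$. Finally, by \eqref{center}, $\mC$ is the centralizer of the invertible objects of $\mZ(\mC_A)$.
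\end{proof}

\begin{prop}\label{ngprop}
Let $G=\Z_n$ with $n=5$ or $7$. Let $\mF$ and $\mF'$ be spherical fusion categories with positive dimensions and simple objects $G\cup\{\rho\}$, satisfying \eqref{ngrule} and $\nu_2(\rho)=1$. Suppose that in both, $G$ lifts to the center with the same non-degenerate quadratic form $q$, and that $\nu_3(\rho)$ is the same. Then $\mF\cong\mF'$.
\end{prop}

\begin{proof}
By a \emph{triple} we mean three representations $K_1,K_2,K_3$ of $G$ on a space of dimension $n$ such that
\[K_i(g)K_{i+1}(h)=\chi(g,h)K_{i+1}(h)K_i(g)\qquad(i\in\Z_3)\]
for a non-degenerate bicharacter $\chi$, and such that the scalar $K_1(g)K_2(g)K_3(g)$ is an even function of $g$. By the Stone--von Neumann theorem, and since $n$ is odd, a triple is irreducible and determined by $\chi$. It can be realized on functions on $\Z_n$ by $K_1(g)f(x)=\zeta^{2gx}f(x)$ and $K_2(g)f(x)=f(x+g)$, for some primitive $n$th root of unity $\zeta$. The operator
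\[\Omega f(x)=\sum_y\zeta^{2xy+y^2}f(y)\]
permutes the $K_i$ cyclically, and it has non-zero trace. The parity $\Pi f(x)=f(-x)$ commutes with $\Omega$ and conjugates $K_i(g)$ to $K_i(-g)$.

\medskip\noindent{\bf Step 1.} Everything except one tetrahedron is determined.

The object $\rho$ spans a module category over the invertible objects. So their associator is trivial, and we can choose isomorphisms $g\ot\rho\cong\rho$ that form an action of $G$. We draw these as dots on one side of a $\rho$-strand, and we define dots on the other side by a rotation through $\pi$. Lines labelled by $G$ can then be omitted from diagrams, leaving dots whose sum in each face is zero. Dots on one side of a strand add. Dots on opposite sides commute up to a bicharacter $\chi$. Naturality of the half-braidings of $G$ with respect to dots gives $\chi(g,g)=q(g)^{\pm1}$, with a sign that depends only on conventions.

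Let $M=\Hom(\one,\rho^{\ot3})$. Let $K_i(g)$ put dots $g$ and $-g$ on the two sides of the $i$th corner of a vertex. These operators satisfy the commutation relations of a triple. Under the pairing of $M$ with itself by the theta graph, the transpose of $K_i(g)$ is $K_{-i}(-g)$, for a suitable numbering. Hence $K_1(g)K_2(g)K_3(g)$ is even, and we have a triple. The rotation of $M$ is a multiple of $\Omega^{\pm1}$, and its trace $\nu_3(\rho)$ fixes the multiple. The rule for transposes fixes the pairing up to a scalar.

We may therefore identify the spaces $M$ of $\mF$ and $\mF'$, with their triples, rotations and pairings. Composing this identification with $g\mapsto-g$ and $\Pi$ gives a second one. A tetrahedral graph with an invertible edge reduces to a dotted theta graph or a simpler diagram. So all $6j$-symbols of $\mF$ and $\mF'$ agree, except possibly the tetrahedron with six edges $\rho$.

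\medskip\noindent{\bf Step 2.} Constraints on the last tetrahedron.

This tetrahedron is a linear form on $M^{\ot4}$. Equivalently, it is the compression $B$ of the rotation $R$ to the $\rho$-isotypic block $M\ot M$ of $\End(\rho\ot\rho)$. The four corners of a diagram give representations $L_1,\dots,L_4$ of $G$ on this block, and $B$ lies in
\[\mT=\{B: BL_i=L_{i+1}B\text{ for all }i\}.\]
Here $L_1L_3$ acts as $K\ot K$, where $K$ belongs to the corner opposite the internal edge. It has $n$ eigenspaces, each of dimension $n$ and irreducible under $L_1,L_2$. Also $L_1L_3L_2L_4$ is a scalar character of $G$ which is even, hence trivial. So $\mT$ is a sum of $n$ lines, and the line indexed by $x$ maps the eigenspace $x$ isomorphically to the eigenspace $-x$.

The operator $L_1L_3$ acts on $\mT$ and is attached to one edge of the tetrahedron. The three edges at one vertex give three such operators, and they form a triple on $\mT$: the commutation relations come from the common vertex, and evenness from $\Pi^{\ot4}$. Using this triple, write $B$ as a function $f$ on $\Z_n$, with $f(x)$ its component on the line $x$. The tetrahedron is invariant under rotation about that vertex. So $f$ lies in an eigenspace of $\Omega$, the same one for $\mF$ and $\mF'$.

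By Step 1, the restriction of $R$ to the blocks of the invertible objects is the same for $\mF$ and $\mF'$. By self-adjointness, so is the component of $R$ from $M\ot M$ to those blocks, and so is $R^2$. Hence $B^2$ is the same, and therefore so is $f(x)f(-x)$. Next, let $1_M$ be the component of $1$ in $M\ot M$; it lies in the eigenspace $0$. From $R(1)=E$ we see that $B(1_M)$ is $-n/d_\rho$ times the projection onto the $K$-invariant line of $M$. So $f(0)$ is non-zero and the same for both categories. The second identification in Step 1 replaces $f(x)$ by $\pm f(-x)$, and the sign is $+$ because $f(0)$ is unchanged.

\medskip\noindent{\bf Step 3.} These constraints determine $f$ up to $\Pi$.

Write $f=f_++f_-$, with $f_+$ even and $f_-$ odd. Then $f_+(0)\neq0$ and $f_+^2-f_-^2$ are known. The operator $\Omega^3$ is a scalar, and the eigenvalues of $\Omega$ have modulus $\sqrt n$. Its traces on even and odd functions are $\frac12\sum_x(\zeta^{3x^2}\pm\zeta^{-x^2})$. It follows that the even and odd parts of each eigenspace have dimension at most $1$, with one exception. For $n=7$ and $\gamma=\sum_x\zeta^{x^2}$, the even part for the eigenvalue $-\gamma$ has dimension $2$. Outside this exception, $f_+$ is determined by $f(0)$, and then $f_-$ is determined up to sign.

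The exceptional eigenspace contains the functions
\[u_k(x)=\gamma\delta_{x,k}-\zeta^{2kx+k^2}+\zeta^{-x^2-2kx}.\]
Put $u=u_0$, $v=u_1+u_{-1}-2(1-\zeta)\gamma^{-1}u_0$ and $v'=u_1-u_{-1}$. Then $u(0)=\gamma$ and $v(0)=0$. Modulo the prime $(29,\zeta-7)$ we have $\gamma=14$, and the values at $x=1,2,3$ are
\[u=(24,23,15),\qquad v=(28,15,15),\qquad v'=(2,2,21).\]
The determinant of $uv,v^2,v'^2$ on these three points is $11$ modulo $29$. So these three functions are linearly independent. Write $f=s_1u+s_2v+s_3v'$. Then $f(0)$ determines $s_1\neq0$, and $f_+^2-f_-^2$ determines $s_1s_2$ and $s_3^2$. Again $f$ is determined up to $\Pi$.

So all $6j$-symbols of $\mF$ and $\mF'$ agree under one of the two identifications.
\end{proof}

\subsection{The center of $2D2$}
The datum in row 11 is that of the center of the even part of the $2D2$ subfactor \cite{GI1}. We use the notation of \eqref{S10}.

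\begin{theorem}\label{2d2}
This datum belongs to at most one MTC.
\end{theorem}

\begin{proof}
Let $\mC$ have this datum.

\medskip\noindent{\bf Step 1.} $A=\one\oplus Y$ is an \'etale algebra.

Let $t_Y,t_X\in\{0,\pm2\}$ be the traces of $\sigma$ on $\Hom(Y,Y\ot Y)$ and $\Hom(X,Y\ot Y)$. The quantum trace of $\sigma$ is $d_Y$, which is real. So $\sigma$ acts on $W_1,W_2$ by $\epsilon\zeta_5^{\pm1}$ with a common sign $\epsilon$, and
\[1+t_Yd_Y+t_Xd_X+\epsilon(d_Y+1)=d_Y.\]
The only solution is $\epsilon=-1$, $t_Y=2$, $t_X=0$. Hence $\sigma$ acts trivially on the $2$-dimensional space $M=\Hom(\one,Y^{\ot3})$, and so does the rotation.

Let $V_0\subset V$ consist of the elements that commute with $\sigma$ and are fixed by $R^2$. Conjugation by $\sigma$ and $R^2$ are rotations of a diagram through $\pi$ about two perpendicular axes. They generate a Klein four-group normalized by $R$, so $R$ preserves $V_0$. On each block of $V$, the operator $R^2$ is a transposition for which $\sigma$ is symmetric. By \eqref{YY}, $\dim V_0=1+3+2+1+1$, and $\sigma$ has the eigenvalues $1,1,1,1,1,-1,-\zeta_5,-\zeta_5^{-1}$ on $V_0$. There $R=\sigma_1\sigma_2\sigma_1$, so $\det R|_{V_0}=-1$. Thus $V_0\cap V^-$ has odd dimension, which is at most $3$ by \eqref{Vm}.

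The vector $\sigma-\sigma^{-1}$ lies in $V_0\cap V^-$ and is not isotropic. It is orthogonal to $E$ and to every $I(m)$, and therefore to $1-E$ and to $I(m)-RI(m)$. So Proposition \ref{alg} applies, with $N$ its orthogonal complement in $V_0\cap V^-$.

\medskip\noindent{\bf Step 2.} $L=\one+2Y+X$ is a Lagrangian algebra.

We have $\dim A=4\vp^2$. Applying $S$ to $\one+Y$ gives
\[\sum_Q d_Q\,[Q]=\one+\vp^2X+(1+\vp^2)Y+\vp W_1+\vp W_2,\]
where $Q$ runs over the simple local modules, $[Q]$ is the underlying object, and $d_Q=\dim[Q]/\dim A$. Each $Q$ has a single twist. So exactly one $Q$ contains $W_i$, and it has $[Q]=W_i$ and $d_Q=\vp$. No $Q$ has $[Q]=X$, since $\vp^4/4$ is not an algebraic integer. The coefficient of $X$ then forces a module with $[Q]=X+Y$ and $d_Q=\vp^2$. Together with $A$, these account for the whole sum.

So $\mC_A^0$ has dimensions $1,\vp,\vp,\vp^2$ and twists $1,\zeta_5^2,\zeta_5^{-2},1$. It is the center of the Fibonacci category. Its Lagrangian algebra is a Lagrangian algebra $L$ of $\mC$ with underlying object $A+X+Y$. Hence $\mC\cong\mZ(\mF)$ with $\mF=\mC_L$.

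\medskip\noindent{\bf Step 3.} The fusion rules of $\mF$.

The rank of $\mF$ is $\dim\End(L)=6$. Let $x\neq\one$ be simple, and let $c_x$ be the multiplicity of $X$ in $\Ind(x)$. By (I4) the twist has trace zero on $\Ind(x)$. Since $\sin(4\pi/5)\notin\mathbb Q(\sqrt5)$ and $\vp d_W=d_X+d_Y$, this has the following consequences. Each $W_i$ occurs $c_x$ times. The objects $Y_1,Y_2$ together occur $c_x$ times. The objects of twist $i$ and of twist $-i$ occur equally often, say $2k_x$ times each. Then
\[d_x=\dim\Ind(x)/D=c_x\vp+k_x,\]
so $k_x$ is a non-negative integer.

The image of $X$ in $\mF$ is $\one+\sum_xc_xx$. By \eqref{YY}, its endomorphism algebra has dimension $\dim\Hom(X,L\ot X)=9$. So $\sum c_x^2=8$. From $\sum c_xd_x=d_X-1=8\vp+4$ we get $\sum c_xk_x=4$. From $\sum d_x^2=D-1=16\vp+11$ we get $\sum k_x^2=3$. Since all five $d_x$ are positive, the pairs $(c_x,k_x)$ are $(1,0),(1,0),(1,1),(1,1),(2,1)$. The dimensions are $\vp,\vp,\vp^2,\vp^2,\vp^3$.

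Let $\rho$ and $\mu$ have dimension $\vp$. Then $\rho\rho^*=\one+z$ with $z$ simple of dimension $\vp$. The object $z\rho$ contains $\rho$, and its complement has dimension $1$. Hence $z=\rho^*$, so $\rho$ is self-dual and $\rho^2=\one+\rho$. Likewise $\mu^2=\one+\mu$. So $\rho\mu$ and $\mu\rho$ are simple. They are distinct, since otherwise $\mF$ would have a fusion subcategory of dimension $5\vp^2$, whereas $D/5\vp^2=2+2/\sqrt5$ is not an algebraic integer. It follows that $\rho\mu\rho$ and $\mu\rho\mu$ are simple of dimension $\vp^3$, and so isomorphic. Finally, (I4) gives
\[D\,\nu_3(\rho\mu)=d_X+d_Y+(\zeta_5+\zeta_5^{-1})d_W=D.\]
The theorem now follows from the next proposition.
\end{proof}

\begin{prop}
There is at most one spherical fusion category with distinct simple objects $\one$, $\rho$, $\mu$, $\rho\mu$, $\mu\rho$, $\rho\mu\rho\cong\mu\rho\mu$, such that $\rho$ and $\mu$ are Fibonacci objects of dimension $\vp$ and $\nu_3(\rho\mu)=1$.
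\end{prop}

\begin{proof}
We use the jellyfish algorithm of \cite{BMPS}, in the spirit of \cite{IMP}. Draw $\rho$ and $\mu$ as two colours, with trivalent vertices normalized so that bigons equal $1$. Two adjacent strands of one colour are then the sum of two channels: $\vp^{-1}$ times the cup-cap, and the diagram in which they fuse to one strand. The space $\Hom(\one,(\rho\mu)^3)$ is spanned by a six-valent vertex $U$, which is invariant under rotation by two strands. Scale $U$ so that two copies joined along three consecutive legs give three parallel strands. This fixes $U$ up to sign.

Every word in $\rho$ and $\mu$ decomposes into simple objects by means of these vertices. So diagrams span all Hom spaces between words. It suffices to show that closed diagrams can be evaluated by rules that do not depend on the category.

Let $K$ consist of two copies of $U$ joined along two adjacent legs. Its eight free legs include one adjacent pair $\rho\rho$ and one adjacent pair $\mu\mu$. Fusing both pairs gives $\kappa U$ for some scalar $\kappa$. Pair $K$ with a second copy of itself. Each $U$ then meets another along four legs, so the value is $\vp^4$. Now compute the same pairing by inserting the two channels on both pairs. Two caps contribute $\vp^2$, a cap with a fusion contributes $0$, and two fusions contribute $\kappa^2\vp^3$. Hence $\kappa^2=1$, and we choose the sign of $U$ so that $\kappa=1$.

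Call a diagram a \emph{train} if it is a row of copies of $U$, all adjacent to the outer region, with a diagram free of $U$ attached below. Consider a $\rho$-arc passing above one $U$. Insert the two channels on the arc and the adjacent $\rho$-leg. The cup-cap term is a train. The other term lies in $\Hom(\one,\rho\mu\rho\mu\rho\mu\rho)$, which has dimension $1$, and fusing its two end legs gives $U$. The diagram $K$ with only $\mu\mu$ fused lies in the same space and has the same property. So the two are equal, and the latter is a train. The same holds for a $\mu$-arc. Applying this to each $U$ in turn, we see that an arc above a train is a combination of trains. By induction, so is every diagram.

Finally, take a closed train containing at least one $U$. At each junction of neighbouring copies of $U$, insert the two channels on adjacent legs of equal colour. Stop after a fusion, and continue after a cap. If three caps occur at one junction, two copies of $U$ cancel. Otherwise at most two caps and one fusion occur at each junction, and the remaining legs form a non-empty alternating word. A diagram free of $U$ with such a boundary vanishes, because by planarity one of its components has exactly one boundary leg. So every closed diagram reduces to diagrams free of $U$, which the Fibonacci relations evaluate.
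\end{proof}

\section{Realization and classification of MTCs}\label{class}

\subsection{The list of modular data}
Two operations act on MTCs and on their data. One is Galois conjugation. The other is a change of spherical structure by a sign character of the universal grading group. Both preserve the property of being determined by the data. A pseudo-unitary MTC acquires positive dimensions after the second operation \cite{ENO1}. We use the following computer-assisted result.

\begin{theorem}[\cite{NRWW,NRW}]\label{list}
\begin{enumerate}
\item A non-trivial prime MTC of rank $\leq11$ with positive dimensions has the data of an entry of Table \ref{tab}, or the hyperbolic datum \eqref{NG}, or one of six data of rank $11$. These six lie in the two Galois orbits labelled $11^{48,634}_{3,1337}$ and $11^{35,581}_{32/5,1964}$ in \cite{NRW}.
\item Up to the two operations, a non-trivial prime MTC of rank $\leq6$ has the data of an entry of Table \ref{tab} or of $\mathcal N_6$.
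\end{enumerate}
\end{theorem}

As a check on our arrangement of the list, \cite[Table I]{NRW} counts
\[4,\ 12,\ 8,\ 10,\ 10,\ 28,\ 20,\ 20,\ 40,\ 44\]
prime data with positive dimensions in ranks $2,\dots,11$. These are the totals in Table \ref{tab}, plus one in rank $8$ and six in rank $11$.

\subsection{Realizations}
Every entry of Table \ref{tab} has a known unitary realization. Rows 3--6 and 9 come from unitary quantum group categories, their modularizations and their complex conjugates. The four conjugates of $(G_2,4)$ with positive dimensions are realized by $(G_2,4)$, $(F_4,3)$ and their complex conjugates.

In row 2, each $(A_1,k)_0$ has $16$ unitary minimal modular extensions \cite{LKW}. For $k=2$, eight are non-pointed. For $k=6$, all have rank $7$. For $k=10$, eight have rank $10$ and eight have rank $11$, and complex conjugation gives $16$ more.

Gauging preserves unitarity \cite{CGPW}. In row 7, a pointed MTC of odd order $n$ has two gaugings, of rank $(n+7)/2$. In row 8, the types (ii)--(v) contribute $4,3,8,8$ categories, of ranks $9,10,10,11$. The categories $(A_1,8)$, $(A_2,3)$, $(A_3,2)$ and $(D_4,2)$ are examples of the four types.

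Row 10 is realized in the centers of the three unitary near-group categories of type $\Z_5+5$ and the two of type $\Z_7+7$ \cite{Iz,EG}. Row 11 is realized in \cite{GI1}.

\subsection{Classification}

\begin{theorem}\label{main}
Let $\mC$ be an MTC of rank $r$. Suppose that $r\leq6$, or that $r\leq11$ and $\mC$ has a pseudo-unitary Galois conjugate. If $r=11$, suppose also that the data of $\mC$ lie outside the two orbits named in Theorem \ref{list}. Then $\mC$ is determined up to ribbon equivalence by its modular data.

The numbers of UMTCs of rank $1,2,\dots,10$ up to ribbon equivalence are
\[1,\ 4,\ 12,\ 18,\ 10,\ 50,\ 28,\ 63,\ 81,\ 76,\]
for a total of $343$. Each of them is a Deligne product of entries of Table \ref{tab}.
\end{theorem}

\begin{proof}
If $r>6$, we may assume by the two operations that $\mC$ has positive dimensions. The data show which fusion subcategories are modular, and an MTC is the Deligne product of any modular subcategory and its centralizer \cite{Mu}. So two MTCs with the same data have prime factorizations with matching data, and we may assume that $\mC$ is prime. By Theorem \ref{list}, the first assertion now follows from Theorems \ref{skein}, \ref{gauge}, \ref{typeA}, \ref{ngthm} and \ref{2d2}.

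In \cite[Table I]{NRW}, the numbers of all data with positive dimensions in ranks $1,\dots,10$ are $1,4,12,18,10,50,28,64,81,76$. The hyperbolic datum of rank $8$ is not realizable. All the others are products of entries of Table \ref{tab}, so they have unitary realizations, and these are unique.
\end{proof}

In the convention of \cite{RSW}, which distinguishes $S$ from $-S$, the total is $686$.

\section{Conjectures and further results}\label{conjs}

Theorem \ref{main} shows that two inequivalent UMTCs with the same data have rank at least $11$. It falls short of the following statement, which reflects the expectation in \cite{NRW}.

\begin{conj}
Every MTC of rank $\leq12$ is determined by its modular data.
\end{conj}

For UMTCs of rank $11$, only the two orbits of Theorem \ref{list} remain. For the second of them, a unitary solution of the pentagon and hexagon equations is reported in \cite{Atlas}. In that datum, the square of the smallest non-trivial simple object has seven summands, and we have no evaluation algorithm for the corresponding diagrams.

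Some of our arguments apply more widely. Case 3 of Theorem \ref{skein} does not use positivity. It also shows that the root lattice part of the category of $\mathfrak{sp}_4$ at $q=e^{\pi i/11}$, which has rank $10$, is determined by its data. Proposition \ref{alg}, apart from its statement on commutativity, does not use a braiding. In any spherical fusion category, it makes $\one\oplus X$ a separable algebra whenever $X\neq\one$ is simple, $\nu_2(X)=1$, and the rotation-invariant trivalent vertices form a non-zero space of dimension at least $\dim V^-$.

\begin{thebibliography}{HLLPR}\small
\bibitem[ACRW]{ACRW} E. Ardonne, M. Cheng, E. Rowell, Z. Wang, Classification of metaplectic modular categories, J. Algebra 466 (2016).
\bibitem[BBCW]{BBCW} M. Barkeshli, P. Bonderson, M. Cheng, Z. Wang, Symmetry fractionalization, defects, and gauging of topological phases, Phys. Rev. B 100 (2019).
\bibitem[BJT]{BJT} D. Barter, C. Jones, H. Tucker, Eigenvalues of rotations and braids in spherical fusion categories, J. Algebra 515 (2018).
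\bibitem[BCPT]{Atlas} J. Berean-Dutcher, C. C\'ordova, J. Parra-Martinez, R. Tuddenham, The Anyon Atlas, arXiv:2610.25439.
\bibitem[BMPS]{BMPS} S. Bigelow, S. Morrison, E. Peters, N. Snyder, Constructing the extended Haagerup planar algebra, Acta Math. 209 (2012).
\bibitem[Br]{Br} A. Brugui\`eres, Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3, Math. Ann. 316 (2000).
\bibitem[BNRW1]{BNRW1} P. Bruillard, S.-H. Ng, E. Rowell, Z. Wang, Rank-finiteness for modular categories, J. Amer. Math. Soc. 29 (2016).
\bibitem[BNRW2]{BNRW2} P. Bruillard, S.-H. Ng, E. Rowell, Z. Wang, On classification of modular categories by rank, Int. Math. Res. Not. (2016).
\bibitem[CST]{CST} K. Coulembier, M. Stroi\'nski, D. Tubbenhauer, Simple algebras and exact module categories, arXiv:2501.06629.
\bibitem[CGY]{CGY} T. Creutzig, T. Gannon, J. Yang, Classification and VOA reconstruction of braided fusion categories of type $\mathfrak{sl}_N$, arXiv:2611.41450.
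\bibitem[CGPW]{CGPW} S. Cui, C. Galindo, J. Plavnik, Z. Wang, On gauging symmetry of modular categories, Comm. Math. Phys. 348 (2016).
\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych, V. Ostrik, The Witt group of non-degenerate braided fusion categories, J. Reine Angew. Math. 677 (2013).
\bibitem[ENO1]{ENO1} P. Etingof, D. Nikshych, V. Ostrik, On fusion categories, Ann. of Math. 162 (2005).
\bibitem[ENO2]{ENO2} P. Etingof, D. Nikshych, V. Ostrik, Fusion categories and homotopy theory, Quantum Topol. 1 (2010).
\bibitem[EG]{EG} D. Evans, T. Gannon, Near-group fusion categories and their doubles, Adv. Math. 255 (2014).
\bibitem[FFRS]{FFRS} J. Fr\"ohlich, J. Fuchs, I. Runkel, C. Schweigert, Correspondences of ribbon categories, Adv. Math. 199 (2006).
\bibitem[GI1]{GI1} P. Grossman, M. Izumi, Drinfeld centers of fusion categories arising from generalized Haagerup subfactors, arXiv:1501.07679.
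\bibitem[GI2]{GI2} P. Grossman, M. Izumi, Infinite families of potential modular data related to quadratic categories, Comm. Math. Phys. 380 (2020).
\bibitem[HLLPR]{HLLPR} H. He, Z. Liu, F. Lu, S. Palcoux, Y. Ren, Triangular prism equations for near-group categories: algebraic solutions and a unitary conjecture, arXiv:2610.11652.
\bibitem[Hu]{Hu} J. Hu, BMW algebra, quantized coordinate algebra and type $C$ Schur--Weyl duality, Represent. Theory 15 (2011).
\bibitem[Iz]{Iz} M. Izumi, The structure of sectors associated with Longo--Rehren inclusions II, Rev. Math. Phys. 13 (2001).
\bibitem[IMP]{IMP} M. Izumi, S. Morrison, D. Penneys, Quotients of $A_2*T_2$, Canad. J. Math. 68 (2016).
\bibitem[JFR]{JFR} T. Johnson-Freyd, D. Reutter, Minimal nondegenerate extensions, J. Amer. Math. Soc. 37 (2024).
\bibitem[KW]{KW} D. Kazhdan, H. Wenzl, Reconstructing monoidal categories, Adv. Soviet Math. 16 (1993).
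\bibitem[KO]{KO} A. Kirillov, V. Ostrik, On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories, Adv. Math. 171 (2002).
\bibitem[Ku]{Ku} G. Kuperberg, The quantum $G_2$ link invariant, Internat. J. Math. 5 (1994).
\bibitem[LKW]{LKW} T. Lan, L. Kong, X.-G. Wen, Modular extensions of unitary braided fusion categories and 2+1D topological/SPT orders with symmetries, Comm. Math. Phys. 351 (2017).
\bibitem[Liu]{Liu} Z. Liu, Composed inclusions of $A_3$ and $A_4$ subfactors, Adv. Math. 279 (2015).
\bibitem[MS]{MS} M. Mignard, P. Schauenburg, Modular categories are not determined by their modular data, Lett. Math. Phys. 111 (2021).
\bibitem[MPS]{MPS} S. Morrison, E. Peters, N. Snyder, Categories generated by a trivalent vertex, Selecta Math. 23 (2017).
\bibitem[Mu]{Mu} M. M\"uger, On the structure of modular categories, Proc. London Math. Soc. 87 (2003).
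\bibitem[NRWW]{NRWW} S.-H. Ng, E. Rowell, Z. Wang, X.-G. Wen, Reconstruction of modular data from $SL_2(\Z)$ representations, Comm. Math. Phys. 402 (2023).
\bibitem[NRW]{NRW} S.-H. Ng, E. Rowell, X.-G. Wen, Classification of modular data up to rank 12, arXiv:2308.09670.
\bibitem[NS1]{NS1} S.-H. Ng, P. Schauenburg, Frobenius--Schur indicators and exponents of spherical categories, Adv. Math. 211 (2007).
\bibitem[NS2]{NS2} S.-H. Ng, P. Schauenburg, Congruence subgroups and generalized Frobenius--Schur indicators, Comm. Math. Phys. 300 (2010).
\bibitem[RSW]{RSW} E. Rowell, R. Stong, Z. Wang, On classification of modular tensor categories, Comm. Math. Phys. 292 (2009).
\bibitem[Sc]{Sc} L. Scott, Matrices and cohomology, Ann. of Math. 105 (1977).
\bibitem[TbW]{TbW} I. Tuba, H. Wenzl, On braided tensor categories of type $BCD$, J. Reine Angew. Math. 581 (2005).
\bibitem[TW]{TW} V. Turaev, H. Wenzl, Semisimple and modular categories from link invariants, Math. Ann. 309 (1997).
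\bibitem[Ve]{Ve} G. Vercleyen, On low-rank multiplicity-free fusion categories, arXiv:2405.20075.
\bibitem[WHL]{WHL} Y.-P. Wang, Y.-t. Huang, S. Lee, The landscape of rational conformal field theories I: bootstrapping characters, arXiv:2612.49653.
\bibitem[Yu]{Yu} Z. Yu, On the realization of a class of $SL(2,\Z)$ representations, J. Noncommut. Geom. 18 (2024).
\end{thebibliography}

\end{document}
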